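\documentclass[10pt,conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cone}{\operatorname{cone}}

\begin{document}

\title{The Smoothed Shadow Size of a Linear Program Is $d^{5/4}/\sigma$ up to Logarithmic Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of Spielman and Teng of bounding the shadow cast on a fixed plane by a polyhedron in $\R^d$ whose $n$ constraints carry Gaussian noise of standard deviation $\sigma$. The size of this shadow governs the number of pivots of the shadow vertex simplex method. Its dependence on the noise was known to lie between $\sigma^{-1/2}$ and $\sigma^{-3/2}$. We show that the largest expected size is $d^{5/4}/\sigma$, up to powers of $L=\log(n/\sigma)$, whenever $d$ is large, $n\ge 2d$ and $2^{-d/400}\le\sigma\le d^{-1/2}L^{-4}$. The upper bound comes from a sum over faces of an internal and an external Gaussian factor. The lower bound comes from an $\ell_1$ minimization problem with classes of different weights, whose pivots we count through Grassmann angles.
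\end{abstract}

\section{Introduction}

Smoothed analysis was introduced by Spielman and Teng \cite{ST} to explain why the simplex method is fast in practice although it is exponential in the worst case. An adversary chooses a linear program, a little Gaussian noise is added to it, and one counts the expected number of pivots. The heart of their analysis is the \emph{shadow bound}, an estimate for the expected number of vertices of the projection of the feasible region onto a fixed plane. The purely random case had been treated by Borgwardt \cite{Borgwardt}, and there the shadow has order $d^{3/2}\sqrt{\log n}$ as $n\to\infty$.

The true order of the smoothed shadow has remained open. For small $\sigma$, the bound $O(d^3n\sigma^{-6})$ of \cite{ST} was followed by $O(dn^2\sigma^{-2}\log n)$ in \cite{DS}, $O(d^3\sigma^{-4})$ in \cite{V}, and $O(d^2\sigma^{-2}\sqrt{\log n})$ in \cite{DH}. Huiberts, Lee and Zhang \cite{HLZ} then proved $O(d^{13/4}\sigma^{-3/2}\log^{7/4}n)$, along with the lower bound $\Omega(\min\{\sigma^{-1/2}d^{-1/2}\log^{-1/4}d,\,2^d\})$. Their experiments suggested growth closer to $\sigma^{-3/4}$. To our knowledge, $3/2$ and $1/2$ are the best noise exponents proved for a fixed plane. Bach and Huiberts \cite{BH} obtained a simplex method with $O(d^{11/4}\sigma^{-1/2}\log^{7/4}n)$ pivots by making one direction of the plane random.

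In this paper we keep the plane fixed and view the problem through its dual, which is $\ell_1$ minimization with a rotating measurement vector.\footnote{A related question is the smoothed length of the Lasso path \cite{LS,Sharma}. There the measurements are fixed and the penalty varies, so a different path is being counted.} Weighted $\ell_1$ minimization is studied in the work of Khajehnejad, Xu, Avestimehr and Hassibi \cite{KXAH} on sparse recovery with prior information. They split the unknowns into classes, give each class its own weight, and analyze the resulting skewed polytope face by face, through Gaussian integrals for internal and external angles. One step of our lower bound likewise analyzes a weighted Gaussian $\ell_1$ problem through Grassmann angles, but we choose the classes and their weights so as to make the number of pivots large.

We make two contributions, which are stated precisely in Section \ref{sec:exp}. With $L=\log(n/\sigma)$, the first is the upper bound $O(d^{5/4}\sigma^{-1}\sqrt{L\log n})$, and the second is the lower bound $\Omega(d^{5/4}\sigma^{-1}L^{-4})$. Together they determine the exponents of both the noise and the dimension. They also show that the $\sigma^{-1/2}$ rate of \cite{BH} is impossible for a fixed plane.

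Several of our tools come from earlier work. Counting the edges of a polygon through its perimeter goes back to \cite{KS}, and playing edge lengths against exterior angles is the method of \cite{HLZ}. Comparing the probabilities of a facet and of its translates is done in \cite{DH,HLZ}. Showing that most bases have large multipliers and large slacks, and then looking at consecutive bases, is the strategy of \cite{BH}. Our lower bound uses a folding construction of the kind found in \cite{Goldfarb,BN,Yarotsky}, as does the lower bound of \cite{HLZ}. What we add to the upper bound is a way to get large multipliers without a random objective (Lemmas \ref{lem:deep} and \ref{lem:bias}). What we add to the lower bound is that the folds survive down to scale about $\sigma$ rather than $\sqrt\sigma$, and that each piece can hold a copy of a weighted Gaussian $\ell_1$ problem.

\section{Model}

Let $n>d\ge3$, and let $|\cdot|$ be the Euclidean norm. We are given $\bar a_1,\dots,\bar a_n\in\R^d$ with $|\bar a_i|\le1$, and a two-dimensional subspace $W$. With independent $g_i\sim\mathcal N(0,I_d)$, put
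\[
a_i=\bar a_i+\sigma g_i,\qquad P=\{x:\ip{a_i}{x}\le1\text{ for all }i\},\qquad Q=\conv(a_1,\dots,a_n).
\]
The \emph{shadow} is the set of vertices of $P$ that maximize some nonzero objective $c\in W$. We write $S(d,n,\sigma)$ for the supremum of its expected size over the $\bar a_i$ and $W$. Scaling all the $a_i$ does not change this size, so $S$ is nonincreasing in $\sigma$.

The dual of maximizing $\ip cx$ over $P$ is
\begin{equation}\label{eq:dual}
\min\Big\{\|\lambda\|_1:\ \sum_i\lambda_ia_i=c,\ \lambda\ge0\Big\}.
\end{equation}
Almost surely each vertex of $P$ has a set $I$ of exactly $d$ tight constraints. If the vertex is in the shadow, then by (\ref{eq:dual}) the facet $\conv(a_i:i\in I)$ of $Q$ meets $W$. The size of the shadow is therefore at most the number $N(W)$ of facets of $Q$ that meet $W$.

We write $L_0=\log n$ and $L=\log(n/\sigma)$. The letter $C$ and the symbols $O$ and $\Omega$ involve only absolute constants. Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function. We use the following standard facts; see \cite{LT} for the concentration bounds.
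\begin{itemize}
\item For $z\ge0$ we have $1/2\le\varphi(z)/\Phi(-z)\le z+1$.
\item A $1$-Lipschitz function of a standard Gaussian vector exceeds its mean by $t$ with probability at most $e^{-t^2/2}$. The mean norm of such a vector in $\R^D$ is at most $\sqrt D$, and the mean operator norm of a standard Gaussian $D\times D'$ matrix is at most $\sqrt D+\sqrt{D'}$.
\item A uniform unit vector in $\R^D$ has a given coordinate larger than $t/\sqrt D$ in modulus with probability at most $2e^{-t^2/2}$.
\end{itemize}
Notation introduced in either of the next two sections is local to that section.

\section{Computation of the Upper Bound}\label{sec:upper}

In this section $\sigma\le1/(4\sqrt{dL_0})$, and $W$ may be any \emph{affine} plane. Let $\Pi$ be the orthogonal projection onto its direction space. Almost surely $Q$ is simplicial, and $Q\cap W$ is either empty or a polygon with one edge for each of the $N(W)$ facets that meet $W$.

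An \emph{oriented simplex} $F$ consists of a $d$-set $I$, affinely independent positions $(a_i)_{i\in I}$, and one of the two unit normals $u$ of their affine hull. Let $h$ be the common value of $\ip u{a_i}$ for $i\in I$, and let $G=\sum_{i\in I}g_i$, where $g_i=(a_i-\bar a_i)/\sigma$. The \emph{internal factor} $f(F)$ is the joint density of $(a_i)_{i\in I}$. The \emph{external factor} is the value at $h$ of
\[
\Psi_F(t)=\prod_{j\notin I}\Phi\Big(\frac{t-\ip u{\bar a_j}}\sigma\Big),
\]
which is the probability that all other points lie below $F$. The expected number of outward oriented facets in a set $\mathcal E$ of oriented simplices is
\[
M(\mathcal E)=\int_{\mathcal E}f(F)\,\Psi_F(h)\,dF ,
\]
where $dF$ is Lebesgue measure on the positions, summed over $I$ and the two orientations. Let $\mathcal H$ be the set of $F$ that meet $W$, so that $M(\mathcal H)=\E N(W)$. We ignore the null set where $\Pi u=0$.

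Call $F$ \emph{typical} if
\[
|g_i|\le4\sqrt{dL_0}\ \ (i\in I),\qquad
\Big|\sum_{i\in I}\pm g_i\Big|\le4d\sqrt{L_0}\ \text{ for all signs},\qquad
\Psi_F(h)\ge n^{-2d}.
\]
The other simplices have $M$-measure at most $2n^d\big((d+2^d)n^{-4d}+n^{-2d}\big)\le1$. A typical simplex has $|a_i|\le2$ for $i\in I$.

All our estimates come from translating $F$ by a vector $\tau$. This keeps $u$ and the function $\Psi_F$, replaces $h$ by $h+\ip u\tau$, and gives
\begin{equation}\label{eq:shift}
\frac{f(F+\tau)}{f(F)}=\exp\Big(-\frac{\ip G\tau}\sigma-\frac{d|\tau|^2}{2\sigma^2}\Big).
\end{equation}
The vector $\tau$ may depend on $F$. Describe $F$ by its centroid $z$ and its \emph{shape}, meaning $I$, $u$ and the differences $a_i-z$. If for each shape the map $z\mapsto z+\tau$ is an affine bijection of determinant $D>0$, then by Fubini's theorem $F\mapsto F+\tau$ is injective and multiplies $dF$ by $D$.

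\subsection{Derivation of the External Estimates}

Put $\eta=\sigma/(100d\sqrt{L_0})$. Call a facet in $\mathcal H$ \emph{clear} if $\ip u{a_j}\le h-\eta|\Pi u|$ for all $j\notin I$.

\begin{lemma}\label{lem:clear}
The expected number of clear facets is at least $0.9\,(\E N(W)-1)$.
\end{lemma}
\begin{IEEEproof}
Translation by $\tau=\eta\,\Pi u/|\Pi u|$ preserves $dF$ and maps $\mathcal H$ onto itself. The expected number is therefore
\[
\int_{\mathcal H}f(F)\Psi_F(h-\eta|\Pi u|)\,dF=\int_{\mathcal H}f(F+\tau)\Psi_F(h)\,dF .
\]
For typical $F$ the ratio (\ref{eq:shift}) is at least $e^{-0.05}$.
\end{IEEEproof}

\begin{lemma}\label{lem:ext}
If $F$ is typical and $|t|\le\sigma/(5\sqrt{L_0})$, then
$\Psi_F(h+t)\ge\Psi_F(h)\exp(-30dL_0^{3/2}|t|/\sigma)$.
\end{lemma}
\begin{IEEEproof}
Let $\psi=-\log\Phi$, so that $|\psi'|=\varphi/\Phi$. For $z\le0$ we have $|\psi'|\le|z|+1\le2\log2+z^2\le2\psi$. For $z\ge0$ we have $|\psi'|\le2\varphi\le2(z+1)\psi$, and $2\varphi\le1/n$ once $z\ge\sqrt{2L_0}$. Hence $|\psi'|\le5\sqrt{L_0}\,\psi+1/n$ everywhere. It follows that $Y=1-\log\Psi_F$ satisfies $|Y'|\le5\sqrt{L_0}\,Y/\sigma$. Since $Y(h)\le3dL_0$ and $e^s-1\le2s$ on $[0,1]$, we get $Y(h+t)-Y(h)\le30dL_0^{3/2}|t|/\sigma$.
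\end{IEEEproof}

\subsection{Derivation of the Internal Estimates}

The hyperplane of $F$ cuts $W$ in a line. Let $p$ be the point of this line nearest to the centroid $z$, and let $V=z-p$. Thus $p$ is the point of $W$ for which $z-p$ is orthogonal both to $u$ and to the direction of the line. For a fixed shape, $z\mapsto p$ is therefore an affine projection of $\R^d$ onto $W$. If $F\in\mathcal H$ is typical, then $|V|\le4$, because the line meets $F$.

Call a number $B\ge\sqrt d$ \emph{admissible} for $W$ if
\[
M\{F\in\mathcal H:\ F\text{ is typical and }\ip GV<-B\}\le1 .
\]
Given such a $B$, put $\epsilon=\sigma/(100B)$. Call $F$ \emph{deep} if it contains a point of $W$ all of whose barycentric coordinates are at least $\epsilon/d$.

\begin{lemma}\label{lem:deep}
The expected number of deep facets is at least $0.9\,(\E N(W)-2)$.
\end{lemma}
\begin{IEEEproof}
Translate by $\tau=-\epsilon V$. If $x\in F\cap W$, then the point $(1-\epsilon)x+\epsilon z$ of $F$ has barycentric coordinates at least $\epsilon/d$. It is moved to $(1-\epsilon)x+\epsilon p\in W$, so $F+\tau$ is deep. The external factor is unchanged, because $\ip uV=0$. The determinant is $(1-\epsilon)^{d-2}\ge0.99$. If $F$ is typical and $\ip GV\ge-B$, then the ratio (\ref{eq:shift}) is at least $e^{-0.02}$. These $F$ make up all of $\mathcal H$ except for a set of $M$-measure at most $2$.
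\end{IEEEproof}

\begin{lemma}\label{lem:count}
If $B$ is admissible for $W$, then $\E N(W)\le CdL_0^{1/4}\sqrt B/\sigma$.
\end{lemma}
\begin{IEEEproof}
Order the edges of $Q\cap W$ cyclically. Let $N'$ count the edges whose facet is deep and whose successor's facet is clear. Then $N'$ is at least the number of deep facets plus the number of clear ones, minus $N(W)$. By Lemmas \ref{lem:clear} and \ref{lem:deep}, $\E N'\ge0.8\,\E N(W)-3$.

Consider such a pair of facets $F,F'$, and a point $x\in W$ showing that $F$ is deep. Some vertex of $F$ is not a vertex of $F'$, so $h'-\ip{u'}x\ge(\epsilon/d)\eta|\Pi u'|$. Within $W$, the point $x$ is thus at distance at least $\epsilon\eta/d$ from the line of the second edge. Hence the length of the first edge, times the exterior angle between the two edges, is at least $\epsilon\eta/d$.

The exterior angles sum to $2\pi$. The perimeter is at most $2\pi\max_i|a_i|$, and $\E\max_i|a_i|\le2$. The Cauchy--Schwarz inequality gives $\sqrt{\epsilon\eta/d}\;\E N'\le2\pi\sqrt2$, and the lemma follows.
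\end{IEEEproof}

Typical simplices in $\mathcal H$ have $|G||V|\le16d\sqrt{L_0}$, so this value of $B$ is always admissible. Therefore
\begin{equation}\label{eq:crude}
\E N(W)\le Cd^{3/2}\sqrt{L_0}/\sigma\qquad\text{for every affine plane }W.
\end{equation}
We now use (\ref{eq:crude}) to improve itself. If $G$ were often aligned with $-V$, then one of $n$ planes parallel to $W$ would meet too many facets.

\begin{lemma}\label{lem:bias}
If $W$ is a linear subspace, then $B=C\sqrt{dL_0}\,L$ is admissible for a suitable absolute constant $C$.
\end{lemma}
\begin{IEEEproof}
Put $r=\sigma/(5\sqrt{dL_0})$. For $K>0$ and $1\le j\le n$, let $\mathcal E_j$ consist of the typical $F\in\mathcal H$ with $j\in I$ and
\begin{equation}\label{eq:bad}
-\ip G{\bar a_j-p}>5K\sqrt{dL_0}+30\sigma dL_0^{3/2}|\ip u{g_j}| .
\end{equation}
Translate $F\in\mathcal E_j$ by $\tau=r(\bar a_j-p)$. Since $p\in W$, the result meets the fixed plane $W+r\bar a_j$. The determinant is $(1-r)^2\ge1/2$. Also $|\tau|\le7r$, so $d|\tau|^2/(2\sigma^2)\le1$.

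Both $a_j$ and $p$ lie in the hyperplane of $F$. Hence $\ip u\tau=-r\sigma\ip u{g_j}$, which is at most $r$ in modulus. By (\ref{eq:shift}), (\ref{eq:bad}) and Lemma \ref{lem:ext}, the product of the internal and external factors is multiplied by at least $e^{K-1}$. With (\ref{eq:crude}) we obtain
\[
M(\mathcal E_j)\le2e^{1-K}\,\E N(W+r\bar a_j)\le Ce^{-K}n^2/\sigma .
\]
For $K$ a large constant multiple of $L$, this gives $\sum_jM(\mathcal E_j)\le1$.

Now let $F\in\mathcal H$ be typical and in no $\mathcal E_j$. We have $V=d^{-1}\sum_{j\in I}(\bar a_j-p)+\sigma G/d$, and the last term has nonnegative inner product with $G$. Moreover $\sum_{j\in I}|\ip u{g_j}|\le4d\sqrt{L_0}$. Averaging the reverse of (\ref{eq:bad}) over $j\in I$ yields
\[
-\ip GV\le5K\sqrt{dL_0}+120\sigma dL_0^2\le C\sqrt{dL_0}\,L .
\]
\end{IEEEproof}

\section{Computation of the Lower Bound}\label{sec:lower}

We first show that a weighted $\ell_1$ problem with $m$ Gaussian measurements has about $m^{3/2}$ pivots. We then build a linear program whose shadow runs through such a problem about $1/(\sigma m^{1/4})$ times.

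\subsection{Derivation of the Grassmann Angles}

Let $\Gamma$ be a standard Gaussian $m\times q$ matrix with columns $\gamma_i$. Let the weights $w_i$ be i.i.d.\ with any law on $[1/2,2]$, independent of $\Gamma$. The polytope associated with the problem $\min\{\sum w_i\lambda_i:\Gamma\lambda=c,\ \lambda\ge0\}$ is the projected skewed simplex $K=\conv(\gamma_i/w_i)$. Call $(\Gamma,w)$ \emph{regular} if $K$ contains the ball of radius $1/25$ about the origin and
\begin{equation}\label{eq:re}
\sqrt m\,|\lambda|\le4|\Gamma\lambda|+36\sqrt{\log q}\,\|\lambda\|_1\qquad\text{for all }\lambda\in\R^q .
\end{equation}
A \emph{quadrant} is a right-angled sector of an affine plane whose apex is the point of the plane nearest to the origin.

\begin{lemma}\label{lem:gauss}
Let $m$ be large, and let $q$ be uniform on $\{100m,100m+1\}$. Fix a quadrant whose apex has norm at most $1/100$. Let $Z$ be the number of facets of $K$ that meet it if $(\Gamma,w)$ is regular, and $Z=0$ otherwise. Then $\E Z=\Omega(m^{3/2}/\log m)$.
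\end{lemma}
\begin{IEEEproof}
\emph{Regularity.} Inequality (\ref{eq:re}) holds with probability $1-Ce^{-\Omega(m)}$; this is \cite[Theorem 1]{RWY} with identity covariance. Next consider
\[
\sup_{|u|=1}\Big(\frac q{\sqrt{2\pi}}-\sum_i\ip{\gamma_i}u_+\Big).
\]
By symmetrization and contraction \cite{LT}, its mean is at most $2\sqrt{qm}$. It is a $\sqrt q$-Lipschitz function of $\Gamma$, so it is at most $3\sqrt{qm}\le0.3q$ except with probability $e^{-m/2}$. In that case $\max_i\ip{\gamma_i}u\ge0.09$ for all unit $u$, and $K$ contains the required ball. So regularity fails with exponentially small probability.

\emph{The sum of the angles.} Almost surely $K$ is simplicial. For a ridge with vertex set $J$, let $\beta(J)$ be the internal angle of $\cone(\gamma_j:j\in J)$ at its apex, that is, its Gaussian measure within its linear span. For each value of $q$ put
\[
A_q=\E\Big[\one_{\rm regular}\sum_J\beta(J)\Big].
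\]
We claim that
\begin{equation}\label{eq:angles}
A_{100m}+A_{100m+1}=\Omega(m^{3/2}/\log m).
\end{equation}

Take $q=100m+1$. Let $\mathcal R_i$ be the event that the system without column $i$ is regular. Let $\mathcal R$ be the event that the full system is regular and all $\mathcal R_i$ hold. Draw an independent $c\sim\mathcal N(0,I_m)$ and maximize $\ip cu$ subject to $\ip{\gamma_j}u\le w_j$ for all $j$. When the feasible set is bounded, write $\mathrm{val}$ for the optimal value and $I$ for the optimal basis.

On $\mathcal R_i$, let $u^i$ be the optimizer without constraint $i$, so that $|u^i|\le25$. As in the sampling lemma of \cite{GW}, almost surely $i\in I$ exactly when $\ip{\gamma_i}{u^i}>w_i$. Integrating over $\gamma_i$ alone gives
\[
\E_{\gamma_i}\big[\ip c{\gamma_i}\one_{i\in I}\big]=\varphi\Big(\frac{w_i}{|u^i|}\Big)\frac{\ip c{u^i}}{|u^i|}\ge\frac1{50}\,\E_{\gamma_i}\big[\ip c{u^i}\one_{i\in I}\big].
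\]
Here $\ip c{u^i}\ge\mathrm{val}\ge0$. The point $c/(2\max_j|\ip{\gamma_j}c|)$ is feasible, so $\mathrm{val}=\Omega(\sqrt{m/\log m})$ with probability tending to one. Multiply the last display by $\one_{\mathcal R_i}$, take expectations, sum over $i$, and use $|I|=m$. By Cauchy--Schwarz, replacing $\mathcal R_i$ by $\mathcal R$ on the left costs an exponentially small amount. Thus
\begin{equation}\label{eq:corr}
\E\Big[\one_{\mathcal R}\sum_{i\in I}\ip c{\gamma_i}\Big]=\Omega\big(m^{3/2}/\sqrt{\log m}\big).
\end{equation}

We now integrate over $c$ first. A facet $I$ is the optimal basis when $c\in\cone(\gamma_j:j\in I)$. The vector $\gamma_i$ is parallel to every facet of this cone except the one generated by $J=I\setminus\{i\}$. Let $H_{J,i}$ be the distance from $\gamma_i$ to the span of that facet. By the divergence theorem, the Gaussian integral of $\ip c{\gamma_i}$ over the cone is $H_{J,i}\,\beta(J)/\sqrt{2\pi}$. So the left side of (\ref{eq:corr}) equals
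\[
\frac1{\sqrt{2\pi}}\,\E\Big[\one_{\mathcal R}\sum_J\beta(J)\sum_{i:\ J\cup\{i\}\text{ is a facet}}H_{J,i}\Big].
\]
Put $T=\sqrt{2\log q}$. Each ridge lies in two facets, so the terms with $H_{J,i}\le T$ contribute at most $2TA_q$ to this expectation. In the other terms, $J$ is also a ridge of the regular system without column $i$. Given that system, $H_{J,i}$ is the modulus of a standard Gaussian. These terms therefore contribute at most $2q\varphi(T)A_{q-1}\le A_{q-1}$. This proves (\ref{eq:angles}).

\emph{From angles to sections.} The law of $K$ and regularity are rotation invariant. So we may fix a regular system and rotate the quadrant at random. Its plane is then $\{x\in U:\ip\omega x=\rho\}$, where $U$ is a uniform three-dimensional subspace, $\omega$ is a uniform unit vector in $U$, and $0\le\rho\le1/100$.

If $\rho=0$, the plane cuts the span of a ridge $J$ in a uniform line. It therefore meets the ridge with probability $2\beta(J)$, which is a Grassmann angle \cite{Grunbaum}. We compare a general $\rho$ with this case, conditionally on $U$. Almost surely the ridge meets $U$ in a segment $[x,x']$ or not at all, and $|x|,|x'|\ge1/25$. Let $\alpha$ be the angle between $x$ and $x'$. For $\rho=0$ the segment is hit with probability $\alpha/\pi$.

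With probability $\sqrt3/2$, the projection of $\omega$ onto the span of $x,x'$ has length at least $1/2$. Given such a length, the conditions $\ip\omega x>\rho$ and $\ip\omega{x'}>\rho$ describe two arcs of a circle. Their half-widths lie in $[\pi/3,\pi/2]$ and their centers are $\alpha$ apart. Their symmetric difference has angle at least $\min\{\alpha,2\pi/3\}\ge2\alpha/3$. So the segment is hit with probability at least $\alpha/(4\pi)$.

The plane thus meets $J$ with probability at least $\beta(J)/2$, and the quadrant does so with probability at least $\beta(J)/8$. Each ridge that is met gives a vertex of the polygon cut out by the plane. The edges that follow these vertices belong to distinct facets meeting the quadrant. The lemma now follows from (\ref{eq:angles}).
\end{IEEEproof}

\subsection{Choice of the Classes and Weights}

For the rest of this section, $d$ exceeds a sufficiently large absolute constant, and
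\begin{equation}\label{eq:range}
n\ge2d,\qquad 2^{-d/400}\le\sigma\le d^{-1/2}L^{-4}.
\end{equation}
In particular $L$ is large. Define
\[
m=\Big\lfloor\frac d{200}\Big\rfloor,\qquad
k=\Big\lfloor\log_2\frac1{\sigma L^3m^{1/4}}\Big\rfloor,\qquad
b_j=\Big(\frac{1-1/k}2\Big)^j,\qquad
\kappa=b_km^{-1/4}.
\]
Then $2\le k\le\min\{2L,m\}$ and $2^{-k}/4\le b_k\le2^{-k}$. Consequently
\begin{equation}\label{eq:scales}
\sigma L^3/4\le\kappa\le2\sigma L^3,\qquad\kappa\sqrt d\le2/L,\qquad b_k^2=\kappa^2\sqrt m .
\end{equation}
The class sizes are $m_j=\lceil mb_j^2\rceil$ for $1\le j\le k$, and $m_0=d-m-\sum_{j\ge1}m_j$. Note that $\sum_{j\ge1}m_j\le2m$, so $m_0\ge d/2$.

The variable is $x=(t,z,v,y)$. Here $t\in\R$, $z=(z_0,\dots,z_{k-1})\in\R^k$, $y\in\R^m$, and $v=(v_0,\dots,v_k)$, where $v_j\in\R^{m_j}$ has coordinate sum zero. This is a Euclidean space of dimension $d$. We use the abbreviations
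\[
\hat y=\frac y{\kappa\sqrt m},\qquad z_k=b_k+\frac{m^{-1/4}y_2}{100}=b_k\Big(1+\frac{\hat y_2}{100}\Big).
\]
Draw $q$ and $\Gamma$ as in Lemma \ref{lem:gauss}. The constraints before perturbation are
\begin{align*}
&\text{class }0:&t+v_{0,l}&\le2,&&l\le m_0,\\
&\text{class }(j,\pm):&t\pm(z_{j-1}-b_{j-1})-z_j+v_{j,l}&\le2,&&l\le m_j,\quad1\le j\le k,\\
&\text{Gaussian class}:&t+\ip{\gamma_i}y/\sqrt m&\le2+\kappa,&&i\le q .
\end{align*}
The classes $(j,\pm)$ fold $z_{j-1}$ about $b_{j-1}$. The variables $v_j$ spread the dual weight of a class evenly over its members, which averages their noise. There are at most $2d$ constraints, and we add copies of $0\le1$ to reach $n$. The plane $W$ is spanned by the linear forms $z_0$ and
\[
c^\circ(x)=4t-\sum_{j=1}^{k-1}b_jz_j+\frac\kappa{400}(y_1-4y_2).
\]

Write the constraints as $\ip{\alpha_i}x\le h_i$. Then $h_i\in[1,4]$, and $h_i$ is constant on each class. Put $\bar a_i=\alpha_i/(61h_i)$. If $\|\Gamma\|\le4\sqrt d$, then all $|\bar a_i|\le1$. After scaling by $1/61$, the perturbed polyhedron is given by
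\begin{equation}\label{eq:pert}
\ip{\alpha_i}x+e_i(x)\le h_i,\qquad e_i(x)=61\sigma h_i\ip{g_i}x .
\end{equation}

Fix a sign pattern $s\in\{\pm1\}^k$. From now on class $j$ means class $(j,s_j)$ when $j\ge1$, and $J$ is the union of the classes $0,\dots,k$. The choice of the $b_j$ gives, by downward induction,
\begin{equation}\label{eq:fold}
\zeta_k\in[b_k/2,\,3b_k/2],\quad\zeta_{j-1}=b_{j-1}\pm\zeta_j\quad\Longrightarrow\quad\zeta_j\in[b_j/k,\,2b_j]\ \text{ for all }j.
\end{equation}
For $\theta\in[-2,2]$ define the class weights
\[
\Lambda_k=b_k(1+\theta/4),\qquad\Lambda_j=b_j+s_{j+1}\Lambda_{j+1}\ \ (1\le j<k),\qquad\Lambda_0=4-\sum_{j\ge1}\Lambda_j .
\]
By (\ref{eq:fold}), $\Lambda_j\in[b_j/k,2b_j]$ for $j\ge1$, and so $\Lambda_0\in[2,4]$. Let $\lambda^\circ\in\R^J$ equal $\Lambda_j/m_j$ on class $j$. Then $|\lambda^\circ|=O(\sqrt{k/m})$. Comparing coefficients shows that the nonzero objective $c_\theta=c^\circ+s_1\Lambda_1z_0\in W$ satisfies
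\begin{equation}\label{eq:obj}
c_\theta(x)=\sum_{i\in J}\lambda_i^\circ\ip{\alpha_i}x+\frac\kappa{400}(y_1+\theta y_2).
\end{equation}

\subsection{Reduction to Weighted $\ell_1$ Minimization}

Let $\mathcal A$ be the event that the following two bounds hold. The matrix with rows $g_i$, $i\in J$, has operator norm at most $4\sqrt d$. For each $j$, its submatrix with the rows of class $j$ and the columns $(t,z)$ has Frobenius norm at most $3\sqrt{m_j(k+1)}$. This event has probability at least $1/2$.

Let $\mathcal B$ be the event that $\Gamma$ and the noise matrix of the Gaussian class both have operator norm at most $4\sqrt d$. It fails with probability at most $2e^{-2d}$.

Let $E$ be the affine space on which the constraints (\ref{eq:pert}) in $J$ are tight. Write $e^j\in\R^{m_j}$ for the vector of the errors $e_i(x)$ in class $j$, and $\bar e^j$ for their mean. The equations of $E$ are
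\begin{equation}\label{eq:solve}
t=2-\bar e^0,\qquad v_j=\bar e^j\one-e^j,\qquad z_{j-1}=b_{j-1}+s_j(z_j+\bar e^0-\bar e^j).
\end{equation}
With zero errors, they have a solution $x^\circ(y)$ that is affine in $y$. It satisfies $|x^\circ(0)|\le4$, and its linear part has norm at most $\sqrt k$. Since $m_0\ge k$, errors $e\in\R^J$ change the solution by $O(k|e|)$. On $\mathcal A$, the equations therefore read $x=x^\circ(y)+Rx$ for a linear map with $\|R\|=O(k\sigma\sqrt d)=O(L^{-3})$. So $E$ is parametrized by an affine map $x(y)$ whose linear part $Dx$ and values satisfy
\begin{equation}\label{eq:graph}
\|Dx\|\le2\sqrt k,\qquad|x(y)|\le6\ \text{ whenever }|\hat y|\le50 .
\end{equation}

Let $I$ be a set of $m$ constraints of the Gaussian class. Almost surely the perturbed rows in $J\cup I$ form a basis of $\R^d$. Call $I$ a \emph{candidate} for $s$ if $\mathcal A$ and $\mathcal B$ hold, and in addition:
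\begin{itemize}
\item the point where $J\cup I$ is tight satisfies all perturbed constraints of the Gaussian class, and has $|\hat y|\le50$;
\item for some $\theta\in[-2,2]$, the coefficients $\lambda$ of $c_\theta$ in this basis satisfy
\begin{equation}\label{eq:cand}
\lambda_I\ge0,\qquad\|\lambda_I\|_1\le\kappa\sqrt m,\qquad|\lambda_I|\le20\kappa\sqrt L .
\end{equation}
\end{itemize}

\begin{lemma}\label{lem:cand}
For each $s$, the expected number of candidates is $\Omega(m^{3/2}/\log m)$.
\end{lemma}
\begin{IEEEproof}
Condition on the noise of the rows in $J$, and assume $\mathcal A$.

\emph{The constraints.} For $\xi=(\xi_0,\hat y)\in\R^{m+1}$, put $X\xi=\xi_0x(0)+\kappa\sqrt m\,Dx\,\hat y$. Then $E=\{X\xi:\xi_0=1\}$, and $\|X\|=O(1)$. Let $\bar g$ be the mean of the $g_i$ in class $0$, so that $|\bar g|\le6$. On $E$ we have $t=2-122\sigma\ip{\bar g}x$. Hence constraint $i$ of the Gaussian class, divided by $\kappa$, is the case $\xi_0=1$ of
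\begin{equation}\label{eq:homog}
\ip{\gamma_i}{\hat y}+\frac{61\sigma(2+\kappa)}\kappa\ip{g_i}{X\xi}\le\xi_0+\frac{122\sigma}\kappa\ip{\bar g}{X\xi}.
\end{equation}
Call the right side $u_0$. By (\ref{eq:scales}), $u_0=\xi_0+O(L^{-3})|\xi|$. The left sides are i.i.d.\ centered Gaussian linear forms. In the coordinates $(u_0,\hat y)$ their covariance matrix is
\[
\begin{pmatrix}\Sigma_{00}&\Sigma_{10}^T\\ \Sigma_{10}&\Sigma_{11}\end{pmatrix}=\begin{pmatrix}0&0\\0&I_m\end{pmatrix}+O(L^{-6})
\]
in operator norm. Put $u=\Sigma_{11}^{1/2}\hat y+u_0\Sigma_{11}^{-1/2}\Sigma_{10}$. The map $\xi\mapsto(u_0,u)$ is within $O(L^{-3})$ of the identity, and the variance becomes $|u|^2+\varsigma^2u_0^2$ with $\varsigma=O(L^{-3})$. The left side of (\ref{eq:homog}) minus its right side is thus
\[
\ip{\tilde\gamma_i}u-w_iu_0,
\]
where the $\tilde\gamma_i\sim\mathcal N(0,I_m)$ and $w_i\sim\mathcal N(1,\varsigma^2)$ are all independent. So the noise has become a set of weights. For either value of $q$, all $w_i$ lie in $[1/2,2]$ with probability at least $1/2$. Conditionally on this, Lemma \ref{lem:gauss} applies to $K=\conv(\tilde\gamma_i/w_i)$.

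\emph{The objective.} On $E$ we may replace $\ip{\alpha_i}x$ by $h_i-e_i(x)$ in (\ref{eq:obj}). As a function of $y$, the sum $\sum_{i\in J}\lambda^\circ_ie_i(x(y))$ has linear part of norm $O(|\lambda^\circ|\sigma\sqrt d\sqrt k)=O(\kappa L^{-2})$. Hence on $E$
\[
c_\theta=\text{const}+\frac{\kappa^2\sqrt m}{400}F_\theta,
\]
where $F_\theta$ is a linear form in $\hat y$, is affine in $\theta$, and is within $O(L^{-2})$ of $\hat y_1+\theta\hat y_2$.

In the new coordinates, $\xi_0$ is a positive multiple of $u_0-\ip ou$ for a vector $o$ with $|o|=O(L^{-3})$. Modulo multiples of $\xi_0$ we can therefore write $F_\theta\equiv\ip{f_1+\theta f_2}u$, where $f_1,f_2$ are within $O(L^{-2})$ of the first two unit vectors. Consequently
\begin{equation}\label{eq:wedge}
p=o+\rho(f_1+\theta f_2)\quad\Longrightarrow\quad\ip pu-u_0\equiv\rho F_\theta\pmod{\xi_0}.
\end{equation}

\emph{The count.} Apply Lemma \ref{lem:gauss} to the quadrant of the plane $o+\operatorname{span}(f_1,f_2)$ whose bisector has direction $f_1$. Suppose that the system is regular and that a facet $I$ meets this quadrant at $p$. Then $|p|\ge1/25$, while $o$ and the apex have norm $O(L^{-3})$. So $p$ has the form in (\ref{eq:wedge}) with $|\theta|\le2$, $\rho\ge1/100$ and $|p|\le4\rho$.

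The vertex $u$ of the polar of $K$ that corresponds to $I$ has $|u|\le25$. Map $(1,u)$ back to $\xi$ and rescale to $\xi_0=1$. This gives the point required of a candidate, with $|\hat y|\le50$.

Write $p=\sum_{i\in I}\tilde\lambda_i\tilde\gamma_i$ with $\tilde\lambda\ge0$ and $\sum w_i\tilde\lambda_i=1$. By (\ref{eq:wedge}), $\rho F_\theta$ differs on $E$ by a constant from $\sum\tilde\lambda_i(\ip{\tilde\gamma_i}u-w_iu_0)$. A linear form that is constant on $E$ lies in the span of the perturbed rows in $J$. Hence
\[
\lambda_I=\frac{\kappa\sqrt m}{400\rho}\,\tilde\lambda .
\]
Now $\|\tilde\lambda\|_1\le2$, and (\ref{eq:re}) gives $\sqrt m|\tilde\lambda|\le16\rho+72\sqrt L$. This proves (\ref{eq:cand}).

Finally, there are at most $2^d$ sets $I$, so imposing $\mathcal B$ lowers the expected count by at most $2^{d+1}e^{-2d}<1$.
\end{IEEEproof}

\subsection{Derivation of Feasibility and Optimality}

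A candidate gives a shadow vertex once the remaining constraints hold and the multipliers on $J$ are positive.

\begin{lemma}\label{lem:valid}
Fix $s$ and $I$. Conditionally on $I$ being a candidate for $s$, with probability at least $1/2$ the set $J\cup I$ is the basis of a vertex in the shadow.
\end{lemma}
\begin{IEEEproof}
Let $x$ be the candidate's point, and let $\lambda$ correspond to the smallest $\theta$ that satisfies (\ref{eq:cand}). We prove Euclidean bounds first, and then turn them into bounds on coordinates.

\emph{The point.} By (\ref{eq:solve}) and (\ref{eq:graph}), $|v|=O(\sigma\sqrt d)$, so $|(v,y)|=O(\kappa\sqrt m)$. Split $e^j$ into the contributions of $(t,z)$ and of $(v,y)$. Using $\mathcal A$, (\ref{eq:scales}) and $\sqrt{m_j}\ge b_k\sqrt m$, we get
\begin{equation}\label{eq:err}
\frac{|e^j|}{\sqrt{m_j}}=O\Big(\sigma\sqrt L+\frac{\sigma\kappa\sqrt m}{b_k}\Big)=O(b_kL^{-5/2}).
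\end{equation}
The same bound holds for $|\bar e^j|$ and for $|v_j|/\sqrt{m_j}$. By (\ref{eq:solve}), each $z_j$ is within $O(b_kL^{-3/2})$ of its value in $x^\circ(y)$. Since $|\hat y|\le50$, (\ref{eq:fold}) then gives
\begin{equation}\label{eq:slack}
z_j\ge b_k/(4L)\qquad(1\le j\le k).
\end{equation}

\emph{The multipliers.} Put $\nu=61\sigma\sum_{i\in J\cup I}\lambda_ih_ig_i$ and $\delta=\lambda_J-\lambda^\circ$. Let $D_j$ be the sum of $\delta$ over class $j$. Compare the identity $c_\theta=\sum_{i\in J\cup I}\lambda_i\alpha_i+\nu$ with (\ref{eq:obj}) in the coordinates $z$, $t$ and $v$. This gives
\[
s_1D_1=-\nu_{z_0},\qquad s_{j+1}D_{j+1}=D_j-\nu_{z_j}\ \ (1\le j<k),\qquad\sum_{j\ge0}D_j=-\|\lambda_I\|_1-\nu_t,
\]
and shows that the multipliers of class $j$ form the vector
\begin{equation}\label{eq:mult}
\frac{\Lambda_j+D_j}{m_j}\,\one-\nu_{v_j}.
\end{equation}
Thus $|D_j|\le\sqrt k|\nu|$ for $j\ge1$, and $|D_0|\le\kappa\sqrt m+2k^{3/2}|\nu|$. It follows that $|\delta|\le\kappa+O(k|\nu|)$. On the other hand, $\mathcal A$ and $\mathcal B$ give
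\[
|\nu|\le C\sigma\sqrt d\,\big(|\lambda^\circ|+|\lambda_I|+|\delta|\big)\le C\sigma\sqrt d\,\big(\sqrt{k/m}+\kappa\sqrt L+k|\nu|\big).
\]
Since $k\sigma\sqrt d=O(L^{-3})$, we conclude that $|\nu|=O(\sigma\sqrt L)$. In particular $\Lambda_j+D_j\ge b_j/(4L)$ for all $j\ge0$.

\emph{Coordinates.} For each $j$ let $O_j$ be an orthogonal map of $\R^{m_j}$ that fixes $\one$. Mix the noise rows of class $j$ by $O_j$. Also apply $O_j$ to the $v_j$ component of every noise row in $J$ and in the Gaussian class. This preserves the law of the noise. The same operation leaves the unperturbed constraints and $c_\theta$ unchanged. It therefore preserves candidacy, $\theta$ and $\lambda_I$, and it replaces $v_j$ and $\nu_{v_j}$ by their images under $O_j$.

Take the $O_j$ independent and Haar distributed, and use a union bound over the coordinates. We find that, conditionally on candidacy, with probability at least $0.9$ we have for all $j$
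\[
\|v_j\|_\infty=O(b_kL^{-2}),\qquad\|\nu_{v_j}\|_\infty=O(\sigma L/\sqrt{m_j}).
\]
Now $b_j/\sqrt{m_j}=\Omega(\min\{b_j,d^{-1/2}\})=\Omega(\kappa)$. So the coordinates of the first term in (\ref{eq:mult}) are $\Omega(\sigma L^2/\sqrt{m_j})$, and all multipliers on $J$ are positive.

It remains to check the classes $(j,-s_j)$ and the added copies of $0\le1$. Their noise is independent of $x$ and of candidacy. With probability at least $0.9$, all their errors satisfy $|e_i(x)|=O(\sigma\sqrt L)$. The added constraints then hold. By (\ref{eq:solve}), member $l$ of class $(j,-s_j)$ has slack
\[
2z_j+2\bar e^0-\bar e^j-v_{j,l}-e_i(x)=2z_j+O(b_kL^{-2}),
\]
which is positive by (\ref{eq:slack}). So $x$ is feasible and $\lambda\ge0$, which means that $x$ is a vertex maximizing $c_\theta$.
\end{IEEEproof}

\section{Exponent Calculation}\label{sec:exp}

We now combine the estimates of the last two sections. Recall that $L=\log(n/\sigma)$.

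\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that, for all $n>d\ge3$ and $0<\sigma\le1/(4\sqrt{d\log n})$,
\[
S(d,n,\sigma)\le C\,\frac{d^{5/4}}\sigma\sqrt{\log n\cdot\min\{L,\sqrt d\}} .
\]
The same bound holds for the expected number of edges of $Q\cap W$.
\end{theorem}
\begin{IEEEproof}
The shadow has at most $N(W)$ vertices. The bound with $\sqrt d$ is (\ref{eq:crude}). The bound with $L$ follows from Lemmas \ref{lem:count} and \ref{lem:bias}.
\end{IEEEproof}

\begin{theorem}\label{thm:lower}
There are absolute constants $C$ and $d_0$ such that, for all $d\ge d_0$, $n\ge2d$ and $2^{-d/400}\le\sigma\le d^{-1/2}L^{-4}$,
\[
S(d,n,\sigma)\ge\frac{d^{5/4}}{C\sigma L^4}.
\]
\end{theorem}
\begin{IEEEproof}
Almost surely, distinct pairs $(s,I)$ give distinct vertices. By Lemmas \ref{lem:cand} and \ref{lem:valid}, the expected number of shadow vertices that come from candidates is
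\[
\Omega\Big(2^k\,\frac{m^{3/2}}{\log m}\Big)=\Omega\Big(\frac{m^{5/4}}{\sigma L^3\log m}\Big).
\]
This expectation is over $q$, $\Gamma$ and the noise. Candidates exist only when $\|\Gamma\|\le4\sqrt d$, and then all $|\bar a_i|\le1$. Hence some fixed choice of $q$ and $\Gamma$ gives a legitimate instance whose expected shadow size is at least this large.
\end{IEEEproof}

As an illustration, let $n\ge2d$ be polynomial in $d$, and let $\sigma=d^{-a}$ with $a>1/2$ fixed. The two theorems give $S=d^{5/4+a+o(1)}$. For $\sigma=1/d$ the exponent is $9/4$, whereas the bounds of \cite{DH} and \cite{HLZ} give $4$ and $19/4$.

Next let $\sigma\to0$, with $d=\lceil400\log_2(1/\sigma)\rceil$ and $n=2d$. Theorem \ref{thm:lower} gives $S\ge\sigma^{-1+o(1)}$. So no shadow bound of the form $\mathrm{poly}(d,n)\,\sigma^{-\alpha}$ holds with $\alpha<1$, while Theorem \ref{thm:upper} gives one with $\alpha=1$. The optimal noise exponent is exactly one.

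We have not determined the logarithmic factors. Nor do we claim that Theorem \ref{thm:upper} is tight outside the range (\ref{eq:range}), for example when $d$ is fixed and $\sigma\to0$.

\end{document}
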